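\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}

\begin{document}
\title{On $\Lambda(p)$ sets in the Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set of matrix positions is a $\sigma(p)$ set if the corresponding
matrix units are unconditional in the Schatten class $S_p$. These
sets are the matrix counterpart of Rudin's $\Lambda(p)$ sets, and
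their maximal size was known when $p$ is an even integer. We
determine it for every real $p>2$, by showing that a random set of
about $n^{1+2/p}$ positions in an $n\times n$ matrix has bounded
$\sigma(p)$ constant. It follows that there is a $\sigma(p)$ set that
is not $\sigma(q)$ for any $q>p$, and an idempotent Schur multiplier
that is bounded on $S_q$ exactly when $p'\leq q\leq p$. The proof
rests on a selection theorem for arbitrary finite families of vectors
in a UMD space.
\end{abstract}
\maketitle

\section{Introduction}
A set of integers is a $\Lambda(p)$ set, for $p>2$, if the $L^p$ and
$L^2$ norms are equivalent on trigonometric polynomials with
frequencies in that set. Equivalently, the corresponding characters
are unconditional in $L^p$. Rudin \cite{Rudin60} introduced these
sets, showed that they have $O(N^{2/p})$ elements in an interval of
length $N$, and constructed examples of this size for even $p$. The
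other exponents were settled by Bourgain \cite{Bourgain89}, who proved
that a random set of this size has bounded $\Lambda(p)$ constant. In
particular, for every $p>2$ there is a $\Lambda(p)$ set that is not
$\Lambda(q)$ for any $q>p$. Talagrand \cite{Talagrand95} extended the
selection argument to $2$-smooth Banach spaces, and a greedy proof of
Bourgain's theorem was recently given by Burstein, Iosevich and Krause
\cite{BIK26}.

For matrices, the role of $L^p$ is played by the Schatten class $S_p$
and that of the characters by the matrix units. Write $\norm{x}_p$
for the $\ell^p$ norm of the singular values of $x=(x_{ij})$, and let
\[\tn{x}_p=\max\bigg\{\Big(\sum_i\Big(\sum_j|x_{ij}|^2\Big)^{p/2}\Big)^{1/p},\
\Big(\sum_j\Big(\sum_i|x_{ij}|^2\Big)^{p/2}\Big)^{1/p}\bigg\}.\]
For $I\subset\bbN\times\bbN$, let $\sigma_p(I)\in[1,\infty]$ be the
least constant such that
\[\norm{x}_p\leq\sigma_p(I)\tn{x}_p\]
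for every complex matrix $x$ with finite support contained in $I$.
One calls $I$ a $\sigma(p)$ set if this constant is finite. By the
noncommutative Khintchine inequality \cite{LustPiquard86}, this
happens if and only if the matrix units indexed by $I$ are
unconditional in $S_p$.

These sets were introduced by Harcharras \cite{Harcharras99} in her
study of Schur multipliers. For each even integer $p>2$ she
constructed a $\sigma(p)$ set that is not $\sigma(q)$ for any $q>p$.
Harcharras, Neuwirth and Oleszkiewicz \cite{HNO01} then gave a
sufficient condition, again for even $p$, in terms of trails in the
bipartite graph with edge set $I$. They also proved the analogue of
Rudin's density bound: for every $p>2$, a set $I$ of positions in an
$m\times n$ matrix with $m\leq n$ satisfies
\begin{equation}\label{e:density}
|I|\ll\sigma_p(I)^2\,m^{2/p}n.
\end{equation}
The constructions in these papers depend on expanding
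$\mathrm{Tr}(x^*x)^{p/2}$, and they leave open the counterpart of
Bourgain's theorem.

\begin{problem}[The $\Lambda(p)$ problem for Schatten classes]
Let $p>2$ be a real number that is not an even integer. Is the bound
\eqref{e:density} attained by sets with bounded $\sigma(p)$ constant?
Is there a $\sigma(p)$ set that is not $\sigma(q)$ for any $q>p$?
\end{problem}

As far as we know, it was not even known whether every $\sigma(3)$
set is a $\sigma(4)$ set.

\begin{rem}
The commutative results do not apply directly. The passage in
\cite{Harcharras99} from a set of integers to a set of matrix
positions requires the $\Lambda(p)$ inequality with operator
coefficients, which Bourgain's theorem does not provide. Talagrand's
theorem is valid in $S_p$, but it compares the norm of a sum with the
$\ell^2$ norm of its coefficients. For matrix units this comparison is
just the inequality $\norm{x}_p\leq\norm{x}_2$.
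\end{rem}

In this paper we answer both questions affirmatively. We obtain the
answer from a general selection theorem in which the $\ell^2$ norm of
the coefficients is replaced by the Rademacher average of the sum.

\subsection{Results}
By a random set of density $\delta$ we mean a set that contains each
element of a given finite set independently with probability
$\delta$. Write $[n]=\{1,\ldots,n\}$.

\begin{thm}\label{t:main}
Let $p>2$ and $b\geq1$. There are constants $c,C>0$, depending only on
$p$ and $b$, with the following property. If $m\leq n\leq m^b$ and
$I\subset[m]\times[n]$ is a random set of density
$\delta\in[m^{2/p-1},1]$, then
\[c\,\delta^{1/2}m^{\frac12-\frac1p}\leq\bbE\,\sigma_p(I)\leq
C\,\delta^{1/2}m^{\frac12-\frac1p}.\]
\end{thm}

For $\delta=m^{2/p-1}$ this gives sets of about $m^{2/p}n$ positions
with bounded $\sigma(p)$ constant. Thus \eqref{e:density} is sharp
for every $p>2$ whenever $m$ and $n$ are polynomially related.

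Passing to infinite sets, we can separate the exponents. Recall that
the idempotent Schur multiplier $M_J$ associated with
$J\subset\bbN\times\bbN$ replaces the entries outside $J$ by zero.

\begin{thm}\label{t:exact}
For every $p>2$ there is a set $J\subset\bbN\times\bbN$ such that
\begin{enumerate}
\item $J$ is a $\sigma(p)$ set, and is not a $\sigma(q)$ set for any $q>p$.
\item $M_J$ is bounded on $S_q$ if and only if $\frac{p}{p-1}\leq q\leq p$.
\end{enumerate}
\end{thm}

\begin{rem}
Caspers and Wildschut \cite{CW19} showed that for $2\leq p<q$ some
Schur multiplier is bounded on $S_p$ and unbounded on $S_q$. In
Theorem \ref{t:exact} the symbol takes only the values $0$ and $1$.
\end{rem}

We now state the selection theorem. Let $X$ be a real Banach space
with UMD constant $\beta$, and of type $\tau\in(1,2]$ with constant
$T$ (see section \ref{s:BKG} for the definitions). Let
$\varphi_1,\ldots,\varphi_N\in X$ be arbitrary nonzero vectors. For
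$a\in\bbR^N$ let
\[R(a)=\Big(\bbE\Big\Vert\sum_{e=1}^N r_ea_e\varphi_e\Big\Vert^2\Big)^{1/2},\]
where the $r_e$ are independent random signs. For $U>0$ consider the
convex set of functionals
\[\calK_U=\Big\{g\in X^*:\ \norm{g}\leq1,\ \
\sum_{e=1}^N|a_eg(\varphi_e)|\leq U R(a)\ \text{ for all }a\in\bbR^N\Big\},\]
and for $I\subset[N]$ let
\[K_U(I)=\max\Big\{\sum_{e\in I}|a_eg(\varphi_e)|:\ g\in\calK_U,\ R(a)\leq1\Big\}.\]

\begin{thm}\label{t:select}
For every $\epsilon>0$ there is $C=C(\epsilon,\beta,\tau,T)$ such
that a random set $I\subset[N]$ of density $\delta$ satisfies
\[\bbE\,K_U(I)\leq C\big(1+N^{\epsilon}\delta^{1-1/\tau}U\big).\]
\end{thm}

In particular, suppose that $\norm{\sum a_e\varphi_e}\leq UR(a)$ for
all $a$. Then $\calK_U$ is the whole unit ball of $X^*$, and $K_U(I)$
is the best constant in the same inequality for the subfamily indexed
by $I$. For a uniformly bounded orthonormal system in $L^p$ one can
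take $U\ll N^{1/2-1/p}$, and this recovers the existence of
$\Lambda(p)$ subsystems of size $N^{2/p-\epsilon}$. We allow smaller
values of $U$ because this lets us avoid the loss $N^\epsilon$ in
Theorem \ref{t:main}.

\begin{rem}
All coefficients in this paper are scalars. We do not address the
corresponding problem for complete $\sigma(p)$ sets or completely
bounded $\Lambda(p)$ sets \cite{Harcharras99}, where the coefficients
are operators of unrestricted dimension.
\end{rem}

\subsection{Outline}
Section \ref{s:BKG} collects the facts we need about Rademacher
averages, martingales and Schatten classes. Theorem \ref{t:select} is
proved in section \ref{s:select}. In section \ref{s:dual} we split a
matrix in the dual unit ball into a part covered by Theorem
\ref{t:select} and a part of small rank, which we estimate directly.
Section \ref{s:back} combines the two estimates to give Theorems
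\ref{t:main} and \ref{t:exact}.

\section{Background}\label{s:BKG}
We refer to \cite{HNVW} for the Banach space theory used here.

\subsection{Rademacher averages and type}
By the contraction principle, $R(a)$ depends only on the numbers
$|a_e|$ and is nondecreasing in each of them. In particular
$|a_e|\norm{\varphi_e}\leq R(a)$.

The space $X$ has type $\tau\in(1,2]$ with constant $T$ if
\[\Big(\bbE\Big\Vert\sum_i r_ix_i\Big\Vert^2\Big)^{1/2}\leq
T\Big(\sum_i\norm{x_i}^\tau\Big)^{1/\tau}\]
for all finite sequences in $X$. Suppose that
$a^{(1)},\ldots,a^{(\ell)}\in\bbR^N$ have disjoint supports and
$R(a^{(i)})\leq1$. The random vectors
$x_i=\sum_e r_ea_e^{(i)}\varphi_e$ are then independent and
symmetric. Inserting new random signs and applying the type inequality,
followed by Minkowski's inequality in $L^{2/\tau}$, gives
\begin{equation}\label{e:upper}
R(a^{(1)}+\cdots+a^{(\ell)})\leq T\ell^{1/\tau}.
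\end{equation}

\subsection{Martingales}
The space $X$ is a UMD space with constant $\beta$ if every
$X$-valued martingale $G_0,\ldots,G_N$ satisfies
\begin{equation}\label{e:UMD}
\bbE\Big\Vert\sum_{k=1}^N\pm(G_k-G_{k-1})\Big\Vert^2\leq
\beta^2\,\bbE\norm{G_N-G_0}^2
\end{equation}
for every fixed choice of signs. The dual $X^*$ is then a UMD space
with the same constant.

\subsection{Schatten classes}
Fix $2<p<\infty$ and set
\[\theta=1-\frac2p.\]
The space $S_p$ is a UMD space \cite{BGM86,Bourgain86} and has type
$2$ \cite{TJ74}. The same holds for its subspace of real $m\times n$
matrices, with constants depending only on $p$. Under the pairing
$\langle x,\rho\rangle=\sum x_{ij}\rho_{ij}$, the dual norm on this
subspace is $\norm{\cdot}_{p'}$.

Taking the matrix units as the vectors $\varphi_e$, we have
\begin{equation}\label{e:Khintchine}
\tn{x}_p\leq\norm{x}_p,\qquad \tn{x}_p\leq R(x)\leq C_p\tn{x}_p.
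\end{equation}
The two lower bounds hold because passing to the diagonal of $xx^*$
or $x^*x$ does not increase the $S_{p/2}$ norm. The upper bound is
the Khintchine inequality of Lust-Piquard \cite{LustPiquard86}.

If $x$ is supported on at most $t$ rows, or on at most $t$ columns,
then H\"older's inequality gives
\begin{equation}\label{e:Holder}
\norm{x}_p\leq\norm{x}_2\leq t^{\theta/2}\tn{x}_p.
\end{equation}
In particular $\sigma_p(I)\leq m^{\theta/2}$ for every
$I\subset[m]\times[n]$.

\subsection{Notation}
The conjugate exponent of $p$ is $p'=p/(p-1)$, and similarly for
other exponents. We write $A\ll B$ if $A\leq CB$ with $C$ depending
only on the fixed parameters of the statement being proved. For a
vector $u$, the symbol $\norm{u}_{\ell^s}$ denotes its usual $\ell^s$
norm.

\section{The Selection Theorem}\label{s:select}
We reveal the coefficients of an extremal sum one at a time, and
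predict the extremal functional by its conditional expectation. The
UMD property bounds the total prediction error. Hence the large terms
of the sum can be located from a short record, and there are few
enough such records for a union bound.

The use of conditional expectations as predictions is familiar from
the minimax analysis of online learning \cite{AABR09}, and the link
between the UMD property and prediction errors measured by Rademacher
averages is due to Foster, Rakhlin and Sridharan \cite{FRS17}.
Locating a set by a short, greedily chosen record goes back to
Kleitman and Winston \cite{KW82}.

Rescaling the vectors does not change $\calK_U$ or $K_U(I)$, so we
assume $\norm{\varphi_e}=1$. Then $K_U(I)\leq N$, and we may assume
that $N$ is large in terms of $\epsilon$. Let
\[\calD=\{2^{-j}:\ 0\leq j\leq\lceil\log_2N\rceil\},\]
and let $\lambda_0\leq1/N$ be the smallest element of $\calD$.

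\subsection{Locating the large terms}
Let $G\in\calK_U$ and $\lambda>0$. Call a set $E\subset[N]$
$(G,\lambda)$-admissible if there is $a\in\bbR^N$ with $R(a)\leq1$
and $|a_eG(\varphi_e)|\geq\lambda$ for all $e\in E$. Subsets of
admissible sets are admissible. The next lemma says that all
admissible sets are nearly contained in one set of moderate size.

\begin{lem}\label{l:container}
For every $G\in\calK_U$ and $\lambda,t>0$ there is a set
$F\subset[N]$ with
\[|F|\leq\Big(\frac{TU}{t}\Big)^{\tau'}\frac t\lambda,\]
such that $|E\setminus F|\leq t/\lambda$ for every
$(G,\lambda)$-admissible set $E$.
\end{lem}
\begin{proof}
Let $h=\lceil t/\lambda\rceil$. Choose a maximal family
$E_1,\ldots,E_\ell$ of disjoint admissible sets of size $h$, and let
$F$ be their union. By maximality, an admissible set has at most
$h-1<t/\lambda$ elements outside $F$.

For each $i$ choose a vector $a^{(i)}$ witnessing that $E_i$ is
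admissible. By the monotonicity of $R$ we may take it supported on
$E_i$. Applying the definition of $\calK_U$ to $\sum_i a^{(i)}$ and
using \eqref{e:upper}, we get $\ell h\lambda\leq UT\ell^{1/\tau}$.
Hence $\ell\leq(TU/h\lambda)^{\tau'}$. Since $h\lambda\geq t$,
\[|F|=\ell h\leq(TU)^{\tau'}(h\lambda)^{1-\tau'}\lambda^{-1}
\leq(TU)^{\tau'}t^{1-\tau'}\lambda^{-1}.\qedhere\]
\end{proof}

\subsection{The martingale of predictions}
For each $I\subset[N]$ fix a pair $(a,g)$ attaining $K_U(I)$, with
$a$ nonnegative and supported on $I$. Round each $a_e$ down to the
nearest element of $\calD\cup\{0\}$, and keep the name $a$ for the
result. Since $|g(\varphi_e)|\leq1$, we have
\begin{equation}\label{e:round}
g\in\calK_U,\qquad R(a)\leq1,\qquad
K_U(I)\leq1+2\sum_e a_e|g(\varphi_e)|.
\end{equation}
We now regard $a$ and $g$ as random variables on the finite
probability space of sets $I$.

Define a filtration $\calF_0\subset\cdots\subset\calF_N$ and a
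martingale $G_k=\bbE[g\,|\,\calF_k]$ inductively, starting with the
trivial $\sigma$-algebra. At step $k$, among the indices not chosen
before, let $e_k$ be the first one that maximizes
$a_e|(g-G_{k-1})(\varphi_e)|$. Denote the maximum by $\gamma_k$.
Choose a sign $\omega_k$ so that $y_k=\omega_ka_{e_k}\varphi_{e_k}$
satisfies
\[(g-G_{k-1})(y_k)=\gamma_k,\]
taking $\omega_k=1$ if $\gamma_k=0$. Let $\calF_k$ be generated by
$\calF_{k-1}$ and the triple $(e_k,a_{e_k},\omega_k)$.

Each triple takes at most $2N(|\calD|+1)\leq N^2$ values.
Consequently $G_k$ takes its values in a deterministic set
\begin{equation}\label{e:list}
\calG_k\subset\calK_U,\qquad|\calG_k|\leq N^{2k},
\end{equation}
where the inclusion follows from the convexity of $\calK_U$.

\begin{lem}\label{l:error}
The total prediction error satisfies
$\bbE\sum_{k=1}^N\gamma_k\leq2\beta$.
\end{lem}
\begin{proof}
Write $d_k=G_k-G_{k-1}$. Since $y_k$ is $\calF_k$-measurable,
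$\bbE\gamma_k=\bbE\,d_k(y_k)$. Let $r_1,\ldots,r_N$ be independent
random signs, independent also of $I$. Then
\begin{align*}
\bbE\sum_k\gamma_k
&=\bbE\Big[\Big(\sum_k r_kd_k\Big)\Big(\sum_l r_ly_l\Big)\Big]\\
&\leq\Big(\bbE\Big\Vert\sum_k r_kd_k\Big\Vert_{X^*}^2\Big)^{1/2}
\Big(\bbE\Big\Vert\sum_l r_ly_l\Big\Vert_X^2\Big)^{1/2}.
\end{align*}
The first factor is at most $2\beta$, by \eqref{e:UMD} in $X^*$ and
the bound $\norm{G_N-G_0}\leq2$. For each fixed $I$, the indices
$e_1,\ldots,e_N$ form a permutation of $[N]$. The average of
$\norm{\sum_l r_ly_l}^2$ over the signs is therefore $R(a)^2\leq1$,
so the second factor is at most $1$.
\end{proof}

\subsection{The union bound}
It remains to count the terms of each size in \eqref{e:round}.

\begin{proof}[\bf Proof of Theorem \ref{t:select}]
Set
\[A=1+N^\epsilon\delta^{1/\tau'}U,\qquad M=N^{\epsilon/2},\qquad t=A/M.\]
We may assume $M\geq3$. For each $G\in\calG_0\cup\cdots\cup\calG_N$
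and $\lambda\in\calD$, fix a set $F(G,\lambda)$ as in Lemma
\ref{l:container}. These sets are deterministic. Since
$\delta^{1/\tau'}U/t\leq1/M$, they satisfy
\[\delta M|F(G,\lambda)|\leq T^{\tau'}M^{1-\tau'}\frac t\lambda
\leq T^{\tau'}\frac t\lambda.\]

For any fixed $F\subset[N]$ we have
\[\bbE M^{|I\cap F|}=(1+\delta(M-1))^{|F|}\leq M^{\delta M|F|},\]
and hence $\Prob(|I\cap F|>\delta M|F|+u)\leq M^{-u}$ for $u\geq0$.
Let $\Omega$ be the event that
\begin{equation}\label{e:good}
|I\cap F(G,\lambda)|\leq T^{\tau'}\frac t\lambda+\frac{6(k+1)}\epsilon
\end{equation}
for all $0\leq k\leq N$, $G\in\calG_k$ and $\lambda\in\calD$. By
\eqref{e:list},
\begin{equation}\label{e:bad}
\Prob(\Omega^c)\leq|\calD|\sum_{k\geq0}N^{2k}N^{-3(k+1)}\leq\frac1N.
\end{equation}

Fix $I\in\Omega$ and put $\gamma_{N+1}=0$. For $\lambda\in\calD$ let
$s_\lambda$ be the least $s\geq0$ with $\gamma_{s+1}<\lambda$. Then
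$\gamma_k\geq\lambda$ for $1\leq k\leq s_\lambda$, so
\begin{equation}\label{e:lengths}
\sum_{\lambda\in\calD}\lambda s_\lambda\leq
\sum_{k=1}^N\ \sum_{\lambda\in\calD,\ \lambda\leq\gamma_k}\lambda
\leq2\sum_{k=1}^N\gamma_k.
\end{equation}
Consider the level set
\[E_\lambda=\{e:\ a_e|g(\varphi_e)|\geq2\lambda\}\subset I,\]
and write $s=s_\lambda$. By the greedy choice, every index
$e\notin\{e_1,\ldots,e_s\}$ satisfies
$a_e|(g-G_s)(\varphi_e)|<\lambda$. Therefore
$E_\lambda\setminus\{e_1,\ldots,e_s\}$ is $(G_s,\lambda)$-admissible.
It has at most $t/\lambda$ elements outside $F(G_s,\lambda)$, and
\eqref{e:good} bounds the number inside. Thus
\begin{equation}\label{e:level}
|E_\lambda|\leq s_\lambda+(1+T^{\tau'})\frac t\lambda
+\frac{6(s_\lambda+1)}{\epsilon}.
\end{equation}

Every $z\in[0,1]$ satisfies
$z\leq2\lambda_0+\sum_{\lambda\in\calD,\,2\lambda\leq z}2\lambda$.
Applying this to each term and using \eqref{e:lengths} and
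\eqref{e:level}, we obtain
\[\sum_e a_e|g(\varphi_e)|\leq2+2\sum_{\lambda\in\calD}\lambda|E_\lambda|
\ll1+|\calD|\,t+\sum_{k=1}^N\gamma_k.\]
Here $|\calD|\,t=A|\calD|N^{-\epsilon/2}\ll A$. By \eqref{e:round}
and Lemma \ref{l:error}, the contribution of $\Omega$ to
$\bbE K_U(I)$ is $O(A)$. The contribution of its complement is at
most $1$, by \eqref{e:bad} and the bound $K_U(I)\leq N$.
\end{proof}

\section{Analysis of the Dual Matrices}\label{s:dual}
By \eqref{e:Khintchine} and \eqref{e:Holder}, the whole unit ball of
$S_{p'}$ lies in $\calK_U$ for $U=m^{\theta/2}$. This already gives
the upper bound in Theorem \ref{t:main} up to a factor $m^\epsilon$.
To remove that factor, we show that $U$ can be lowered by a power of
$m$ after subtracting a matrix of small rank whose factors have small
entries. The splitting is in the spirit of the one used by Kahn and
Szemer\'edi for the second eigenvalue of a random graph \cite{FKS89}.
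All matrices in this section are real and of size $m\times n$, with
$m\leq n$.

\subsection{A decomposition}
For an integer $1\leq k\leq m$, call a matrix $\rho_0$ $k$-flat if
$\norm{\rho_0}_2\leq1$ and $\rho_0=\sum_{l=1}^k u_lv_l^{\top}$, where
\[\norm{u_l}_{\ell^2},\ \norm{v_l}_{\ell^2}\leq1,\qquad
\norm{u_l}_{\ell^\infty},\ \norm{v_l}_{\ell^\infty}\leq\frac{k}{\sqrt m}.\]

\begin{lem}\label{l:split}
Every $\rho$ with $\norm{\rho}_{p'}\leq1$ can be written as
$\rho=\rho_0+\rho_1$, where $\rho_0$ is $k$-flat,
$\norm{\rho_1}_{p'}\leq2$, and
\[\sum_{i,j}|x_{ij}(\rho_1)_{ij}|\leq3\Big(\frac mk\Big)^{\theta/2}\tn{x}_p
\qquad\text{for all }x.\]
\end{lem}
\begin{proof}
Let $\rho=\sum_{l=1}^m s_lu_lv_l^\top$ be a singular value
decomposition with $s_1\geq s_2\geq\cdots$, so that
$s_l\leq l^{-1/p'}$. Let $\tilde\rho$ be the sum of the first $k$
terms. Since $(2-p')/p'=\theta$,
\[\norm{\rho-\tilde\rho}_2^2\leq s_k^{2-p'}\sum_l s_l^{p'}\leq k^{-\theta}.\]

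Call row $i$ heavy if $\sum_{l\leq k}u_l(i)^2>k^2/m$, and column $j$
heavy if $\sum_{l\leq k}v_l(j)^2>k^2/m$. There are at most $m/k$
heavy rows and at most $m/k$ heavy columns. Let $\rho_0$ be obtained
from $\tilde\rho$ by replacing these rows and columns by zero. Then
$\norm{\rho_0}_2\leq\norm{\rho_0}_{p'}\leq1$. Absorbing the factors
$s_l\leq1$ into the truncated vectors $u_l$ shows that $\rho_0$ is
$k$-flat.

The remainder $\rho_1=\rho-\rho_0$ satisfies
$\norm{\rho_1}_{p'}\leq2$. It is the sum of $\rho-\tilde\rho$, a
matrix supported on the heavy rows, and a matrix supported on the
heavy columns. The last two are restrictions of $\tilde\rho$, so they
have Hilbert--Schmidt norm at most $1$. By the Cauchy--Schwarz
inequality and \eqref{e:Holder}, each of the three contributes at
most $(m/k)^{\theta/2}\tn{x}_p$ to the sum.
\end{proof}

\subsection{Sampling flat matrices}
Flat matrices have few degrees of freedom, so a random set samples
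all of them accurately at once.

\begin{lem}\label{l:flat}
Let $m\leq n\leq m^b$ with $m$ large in terms of $p$ and $b$, and let
$k=\lceil m^{1/(4p)}\rceil$. Let $I\subset[m]\times[n]$ be a random
set of density $\delta\geq m^{-\theta}$. With probability at least
$1-1/n$, every $k$-flat matrix $\rho_0$ satisfies
\[\sum_{(i,j)\in I}(\rho_0)_{ij}^2\leq2\delta.\]
\end{lem}
\begin{proof}
Let $\xi_{ij}$ be the indicator of the event $(i,j)\in I$, and define
\[B(f,w)=\sum_{i,j}(\xi_{ij}-\delta)f(i)w(j).\]
Put $h=\lfloor m/k^2\rfloor$. Suppose first that $f\in\bbR^m$ and
$w\in\bbR^n$ each have exactly $h$ nonzero entries, all equal to
$\pm1/h$. Then $h^2B(f,w)$ is a sum of $h^2$ independent centered
variables, each bounded by $1$ and of variance at most $\delta$.
Bernstein's inequality gives
\[\Prob\Big(B(f,w)>\frac\delta{k^2}\Big)\leq
\exp\Big(-\frac{\delta h^2}{3k^4}\Big).\]
There are at most $(2n)^{2h}$ such pairs, while
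\[\frac{\delta h}{k^4}\gg\frac{m^{2/p}}{k^6}\gg m^{1/(2p)}.\]
Since $\log n\leq b\log m$, with probability at least $1-1/n$ we have
$B(f,w)\leq\delta/k^2$ for all these pairs.

The vectors just considered are the extreme points of the polytope
defined by $\norm{f}_{\ell^1}\leq1$ and
$\norm{f}_{\ell^\infty}\leq1/h$. By bilinearity, the bound extends to
all $f$ and $w$ satisfying these two inequalities. If
$\rho_0=\sum_l u_lv_l^\top$ is $k$-flat, then the pointwise products
$u_lu_{l'}$ and $v_lv_{l'}$ do satisfy them. Hence
\[\sum_{(i,j)\in I}(\rho_0)_{ij}^2=\delta\norm{\rho_0}_2^2+
\sum_{l,l'=1}^kB(u_lu_{l'},v_lv_{l'})\leq2\delta.\qedhere\]
\end{proof}

\section{Back to $\sigma(p)$ Sets}\label{s:back}
The two lemmas of section \ref{s:dual} and the selection theorem now
give the remaining results.

\begin{proof}[\bf Proof of Theorem \ref{t:main}]
Since $1\leq\sigma_p(I)\leq m^{\theta/2}$, we may assume that $m$ is
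large in terms of $p$ and $b$. Let $k=\lceil m^{1/(4p)}\rceil$. Apply
Theorem \ref{t:select} to the $N=mn$ matrix units in the real
$m\times n$ Schatten class, with
\[\tau=2,\qquad U=\frac32\Big(\frac mk\Big)^{\theta/2},\qquad
\epsilon=\frac{\theta}{8p(b+1)}.\]
Then $N^\epsilon\leq k^{\theta/2}$. As $\delta m^\theta\geq1$, we get
\begin{equation}\label{e:EK}
\bbE K_U(I)\ll\delta^{1/2}m^{\theta/2}.
\end{equation}

Suppose that $I$ satisfies the conclusion of Lemma \ref{l:flat}, and
let $x$ be a real matrix supported on $I$. Choose a real $\rho$ with
$\norm{\rho}_{p'}\leq1$ and $\langle x,\rho\rangle=\norm{x}_p$, and
decompose it as in Lemma \ref{l:split}. Since $\tn{\cdot}_p\leq R$,
the matrix $\rho_1/2$ lies in $\calK_U$. By \eqref{e:Khintchine} and
\eqref{e:Holder},
\begin{align*}
\norm{x}_p&=\langle x,\rho_1\rangle+\langle x,\rho_0\rangle
\leq2K_U(I)R(x)+(2\delta)^{1/2}\norm{x}_2\\
&\ll\big(K_U(I)+\delta^{1/2}m^{\theta/2}\big)\tn{x}_p.
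\end{align*}
Separating real and imaginary parts extends this to complex $x$ at
the cost of a factor $2$. The sets excluded by Lemma \ref{l:flat}
contribute at most $m^{\theta/2}/n\leq1$ to $\bbE\sigma_p(I)$.
Together with \eqref{e:EK}, this proves the upper bound.

For the lower bound, note that $\delta n\geq\delta m\geq m^{2/p}$. By
Chernoff's inequality, with probability at least $3/4$ every row
contains between $\delta n/2$ and $2\delta n$ elements of $I$, and
every column contains at most $2\delta m$. On this event let $x$ be
the indicator matrix of $I$. Testing its operator norm on constant
vectors gives, for every $2<q<\infty$,
\[\norm{x}_q\geq\frac{|I|}{\sqrt{mn}}\geq\frac{\delta\sqrt{mn}}2,
\qquad\text{whereas}\qquad\tn{x}_q\leq m^{1/q}(2\delta n)^{1/2}.\]
Therefore
\begin{equation}\label{e:lower}
\norm{x}_q\geq\tfrac13\,\delta^{1/2}m^{\frac12-\frac1q}\,\tn{x}_q.
\end{equation}
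Taking $q=p$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:exact}]
Take $m=n$ and $\delta=n^{-\theta}$ in the preceding proof. By
Markov's inequality and \eqref{e:lower}, for every large $n$ there is
a set $I_n\subset[n]\times[n]$ with $\sigma_p(I_n)\leq2C$ whose
indicator matrix $x_n$ satisfies
\[\norm{x_n}_q\geq\tfrac13\,n^{\frac1p-\frac1q}\,\tn{x_n}_q
\qquad(p<q<\infty).\]

Fix such a $q$. By \eqref{e:Khintchine} with exponent $q$, we can
change the signs of the entries of $x_n$ to get a matrix $y$ with
$\norm{y}_q\leq C_q\tn{x_n}_q$. Let $I^+$ and $I^-$ be the sets where
$y$ equals $1$ and $-1$. Then $x_n=M_{I^+}y-M_{I^-}y$, so one of these
two multipliers has norm at least $n^{1/p-1/q}/(6C_q)$ on $S_q$.
Applying this with $q_l=p+1/l$ and sufficiently large $n_l$, we obtain
for each $l\geq1$ a set $J_l\subset I_{n_l}$ such that $M_{J_l}$ has
norm at least $l$ on $S_{q_l}$.

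Let $J$ be formed by placing the sets $J_l$ in consecutive diagonal
blocks. A matrix $x$ supported on $J$ is a direct sum of matrices
$x^{(l)}$ supported on these blocks, and
\[\norm{x}_p^p=\sum_l\norm{x^{(l)}}_p^p\leq(2C)^p\sum_l\tn{x^{(l)}}_p^p
\leq2(2C)^p\tn{x}_p^p.\]
So $J$ is a $\sigma(p)$ set.

For any $q>2$ and any finitely supported matrix $x$ we have
\begin{equation}\label{e:multiplier}
\norm{M_Jx}_q\leq\sigma_q(J)\tn{M_Jx}_q\leq\sigma_q(J)\tn{x}_q
\leq\sigma_q(J)\norm{x}_q.
\end{equation}
Thus $M_J$ is bounded on $S_p$. By duality and interpolation it is
bounded on $S_q$ for $p'\leq q\leq p$. If it were bounded on $S_q$ for
some $q>p$, interpolation would bound its norms on $S_{q_l}$ uniformly
for large $l$, contradicting the choice of $J_l$. Hence $M_J$ is
unbounded on $S_q$ for $q>p$, and by duality also for $q<p'$. Finally,
\eqref{e:multiplier} shows that $\sigma_q(J)=\infty$ for every $q>p$.
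\end{proof}

\end{document}
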